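\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{q}{Question}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbb{A}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\Ga}{\mathbf{G}_a}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\OG}{\mathrm{OG}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\uu}{\mathfrak{u}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\oo}{\mathfrak{o}}
\newcommand{\cN}{\mathcal{N}}
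\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}

\begin{document}

\title{The unramified computation for the Ginzburg--Hundley $E_8$-integral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Rankin--Selberg integral on $E_8$ proposed by Ginzburg and Hundley represents the adjoint $L$-function of $\GL_5$. We evaluate the unramified local integral directly only to first order. All higher terms are then determined by a rigidity theorem for Euler products over curves of genus zero and one.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $k$ be a number field with adele ring $\A$, and let $\pi$ be a cuspidal automorphic representation of $\GL_n(\A)$. Outside a finite set of places $\Sigma$, the Satake parameters $z_v$ of $\pi$ act on $\mathfrak{sl}_n(\C)$ by conjugation. They define the adjoint $L$-function
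$$L^\Sigma(s,\pi,\Ad)=\prod_{v\notin\Sigma}\det\big(1-q_v^{-s}\Ad(z_v)\big)^{-1}.$$
Representing such a product by an automorphic integral takes two steps. The \textit{unfolding} writes the integral as a product of local integrals, and the \textit{unramified computation} identifies almost all of the factors.

For $n=5$, Ginzburg and Hundley \cite{GH} found an Eulerian integral on $E_8$ in 2008 and proposed it as a representation of the adjoint $L$-function. As far as we know, the second step has remained open.

\begin{q}\label{question}
Is the unramified local factor of the Ginzburg--Hundley integral equal to the adjoint $L$-factor of $\GL_5$, divided by the normalizing factor of the Eisenstein series?
\end{q}

We answer this question affirmatively at almost all places, which is what the integral representation requires. We first review the cases of lower rank, and then describe the integral, our results and the method.

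\subsection{Integral representations of adjoint $L$-functions}

For $n\geq3$, these constructions use degenerate Eisenstein series on exceptional groups.
\begin{itemize}
\item (Ginzburg \cite{Gi}). For $n=3$, a cusp form is integrated against the restriction to $\SL_3$ of an Eisenstein series on $G_2$. Hundley \cite{Hu} treated the quasi-split form $\mathrm{SU}_{2,1}$.
\item (Bump--Ginzburg \cite{BG}). For $n=4$, the kernel is obtained from an Eisenstein series on $F_4$. The form $\mathrm{SU}_{2,2}$ was treated recently by Ma \cite{Ma}.
\item (Ginzburg--Hundley \cite{GH}). For $n=5$, the kernel is a Fourier coefficient of an Eisenstein series on $E_8$.
\end{itemize}
In the first two cases, the local integral is evaluated explicitly and compared with the character of the symmetric algebra of $\mathfrak{sl}_n$.

The holomorphy of adjoint $L$-functions is a separate question. It has been approached through the trace formula and quotients of Dedekind zeta functions \cite{JZ,Ya}; see \cite{AH} for recently announced results on Artin holomorphy. We use none of that work, and we make no claim about poles.

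\subsection{The $E_8$-integral}\label{subsection integral}

Let $G$ be the split group of type $E_8$, with the Bourbaki numbering of the simple roots, and put $\omega=\omega_5$. The corresponding maximal parabolic subgroup $P$ has Levi factor of type $A_4\times A_3$ and modulus character $|\omega|^{11}$.

Let $X\simeq G/P$ be the variety of highest weight lines in the representation of highest weight $\omega$, and let $X^\bullet$ be the cone of nonzero vectors on these lines. A section of the degenerate principal series is a smooth function $\Phi_s$ on $X^\bullet(\A)$ with $\Phi_s(a\xi)=|a|^{-s-5}\Phi_s(\xi)$. Its Eisenstein series is
$$E(g,\Phi_s)=\sum_{\xi\in X^\bullet(k)/k^\times}\Phi_s(g^{-1}\xi),\qquad \mathrm{Re}(s)>6.$$
The normalizing factor, recalled in Lemma \ref{lemma Eisenstein}, is
\begin{equation}\label{equation N}
\begin{split}
\cN(s)={}&\zeta(s+1)\zeta(s+2)^2\zeta(s+3)^2\zeta(s+4)\zeta(s+5)\\
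&\times\zeta(2s)\zeta(2s+1)\zeta(2s+2)^2\zeta(2s+3)\zeta(2s+4)\\
&\times\zeta(3s)\zeta(3s+1)\zeta(3s+2)\zeta(3s+3)\,\zeta(4s)\zeta(4s+2)\,\zeta(5s).
\end{split}
\end{equation}
The nilpotent orbit $A_4$ determines a unipotent group $U$ of dimension $90$ and a homomorphism $f:U\to\Ga$ fixed by a subgroup $H\simeq\SL_5$ (see \S\ref{subsection spinor}). For $\varphi\in\pi$, the integral in question is
$$\mathcal{I}(\varphi,\Phi_s)=\int_{[H]}\varphi(h)\int_{[U]}E(uh,\Phi_s)\,\psi(f(u))\,du\,dh.$$
The construction and its Eulerian property are due to \cite{GH}. We work in our own coordinates and include a proof of the unfolding, since we also need it for noncuspidal functions over function fields.

\subsection{Main results}

The local integrals $I_v$ are defined in \eqref{equation local integral}.

\begin{mainthm}\label{theorem A}
There is an absolute constant $p_0$ with the following property. Let $\varphi\in\pi$ and $\Phi_s$ be factorizable. Let $\Sigma$ be a finite set containing the archimedean places, the places of residue characteristic less than $p_0$, and the places where the data are not normalized and unramified. Then, for $\mathrm{Re}(s)\gg0$,
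$$\mathcal{I}(\varphi,\Phi_s)=\frac{L^\Sigma(s,\pi,\Ad)}{\cN^\Sigma(s)}\prod_{v\in\Sigma}I_v(W_v,\Phi_{s,v}).$$
\end{mainthm}

The underlying local identity is Theorem \ref{theorem local}. We deduce it from the following statement, which does not involve any group.

\begin{mainthm}\label{theorem B}
For positive integers $m$ and $D$ there is a constant $q_0$ with the following property. Let $q\geq q_0$ be a prime power, let $\lambda_1,\dots,\lambda_m\in\C^\times$, and let
$$J_d(t)=1+(\lambda_1^d+\dots+\lambda_m^d)\,t+O(t^2)\in\C[[t]],\qquad d\geq1.$$
For a curve $C$ over $\F_q$, put $Z_C(t)=\prod_{v\in|C|}J_{\deg v}(t^{\deg v})$. Suppose that there is a nonzero polynomial $R$ of degree at most $D$ such that, for every $C$ of genus $g_C\leq1$, the series $RZ_C$ is a polynomial of degree $\deg R+m(2g_C-2)$. Then
$$Z_{\PP^1}(t)=\prod_{i=1}^m\frac1{(1-\lambda_it)(1-q\lambda_it)}.$$
\end{mainthm}

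\subsection{Obstacles and method}

\subsubsection{Rigidity of Euler products}
Each coefficient of the unramified integral is an oscillatory integral in $86$ variables. We compute only the coefficient of $q^{-s}$. We then form the Euler product of the unknown local factors over a curve. The functional equation of the Eisenstein series shows that this product is rational of degree $24(2g_C-2)$, and Theorem \ref{theorem B} identifies it. The transfer principle of Cluckers and Loeser \cite{CL} carries the result to characteristic zero.

The idea that analytic continuation restricts the local factors of an Euler product goes back to Estermann \cite{Es} and Kurokawa \cite{Ku}. Functional equations over function fields are also used to characterize local $\gamma$-factors, as in \cite{HL}, where the unramified factors are known in advance. Here the unramified factors are the unknowns, and the information comes from varying the curve.

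\subsubsection{Degenerate orbits}
On curves of small genus we test the integral against Eisenstein series on $H$, so cuspidality cannot be used to discard terms. We show instead that every orbit other than the main one either contributes zero or is stabilized by a suitable cocharacter (Proposition \ref{proposition degenerate}). One Hecke operator then removes all these terms. The proof is a dimension count for a moment map, in the spirit of \cite{Kn}, and needs no list of double cosets.

\subsection{Notation and conventions}

\subsubsection{Groups}
Roots of $G$ have square length $2$, and we identify weights with coweights. Let $B=TN$ be the upper triangular Borel subgroup of $H=\SL_5$. We use the cocharacters
$$\theta(y)=\mathrm{diag}(y,1,1,1,y^{-1}),\qquad \rho(y)=\mathrm{diag}(y^2,y,1,y^{-1},y^{-2}).$$
Lie algebras are written in Gothic letters, and a subscript $x$ denotes a stabilizer. All data are defined over $\Q$ and spread out over $\Z[1/(p_0-1)!]$. We enlarge $p_0$ finitely many times without comment.

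\subsubsection{Fields and measures}
A nonarchimedean local field has ring of integers $\oo$, uniformizer $\varpi$ and residue field $\F_q$. We write $t=q^{-s}$. The norm $\|\cdot\|$ on a representation is the maximum norm for its integral structure, and the adelic norm is the product of the local ones. Integral points have volume one, and global measures are product measures. For a group $K$ over a global field, $[K]=K(k)\backslash K(\A)$, and $\psi$ is a nontrivial character of $[\Ga]$. Curves are smooth, projective and geometrically connected.

\section{Euler products on curves}

This section proves Theorem \ref{theorem B}. We begin with a lemma on power sums.

\begin{lem}\label{lemma monomials}
Let $K$ be a field of characteristic zero, and let $\xi_1,\dots,\xi_l$ be nonzero Puiseux series over $K$ of positive order. Suppose that $\sum_i\xi_i^r\in K[[t^r]]$ for every $r\geq1$. Then $\xi_i=c_it^{n_i}$ with $c_i\in K^\times$ and $n_i\in\Z_{>0}$.
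\end{lem}

\begin{proof}
Let $n$ be the least order of the $\xi_i$, attained on the set of indices $\Lambda$. For $i\in\Lambda$ write $\xi_i=c_it^n(1+\eta_i)$ with $\eta_i$ of positive order. Fix a rational number $e\geq0$. The coefficient of $t^e$ in $(1+\eta_i)^r$ is a polynomial $p_{i,e}(r)$. For large $r$, the coefficient of $t^{nr+e}$ in $\sum_i\xi_i^r$ is
\begin{equation}\label{equation exponential polynomial}
\sum_{i\in\Lambda}c_i^r\,p_{i,e}(r).
\end{equation}
By hypothesis it vanishes unless $n+e/r\in\Z$.

For $e=0$ the sum is not eventually zero, so $n\in\Z$. For $e>0$ it therefore vanishes for all large $r$. An exponential polynomial with this property vanishes for all $r\geq1$. Thus $\sum_\Lambda\xi_i^r=\sum_\Lambda(c_it^n)^r$ for all $r\geq 1$, and so the two multisets agree. Remove these terms and repeat.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem B}]
We may assume $R(0)\neq0$. M\"obius inversion for the number of closed points of each degree gives
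$$\log Z_C=\sum_{r\geq1}\#C(\F_{q^r})\frac{v_r(t)}r,\qquad v_r(t)=\sum_{n\geq1}\frac{\mu(n)}n\log J_{rn}(t^{rn}).$$
The series $w_r=q^{r/2}v_r$ are independent of $C$ and satisfy
\begin{equation}\label{equation wr}
w_r\in\C[[t^r]],\qquad w_r=\sum_i(q^{1/2}\lambda_it)^r+O(t^{2r}).
\end{equation}
With $y=x+x^{-1}$, define
$$\mathcal{F}(y,t)=\exp\Big(-\sum_{r\geq1}(x^r+x^{-r})\frac{w_r(t)}r\Big).$$
If $C$ is an elliptic curve with Frobenius trace $a$, then $Z_C=Z_{\PP^1}\mathcal{F}(aq^{-1/2},t)$.

Put $R_0=RZ_{\PP^1}$, a polynomial of degree $\deg R-2m$. The coefficient of $t^d$ in $R_0\mathcal{F}$ is a polynomial in $y$ of degree at most $d$. For $d>\deg R$ it vanishes at all the numbers $aq^{-1/2}$. Every integer $a$ prime to $q$ with $|a|\leq2\sqrt q$ is a Frobenius trace \cite[Theorem 4.1]{Wa}. Hence this coefficient vanishes identically once $q$ is large in terms of $d$.

Suppose that there is a sequence of counterexamples with $q\to\infty$. Take their ultraproduct, coefficient by coefficient, along a nonprincipal ultrafilter. We obtain elements $q,\lambda_i\in K^\times$, polynomials $R,R_0$ and series $w_r$ over an algebraically closed field $K$ of characteristic zero. They satisfy \eqref{equation wr} and $\deg R_0=\deg R-2m$. By the previous paragraph, $R_0\mathcal{F}$ is now a polynomial in $y$ and $t$, of degree at most $\deg R$ in $t$.

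Factor $\mathcal{F}$ as a polynomial in $y$ over the field of Puiseux series. Since $\mathcal{F}\equiv1\bmod t$, its roots have negative order. We write them as $\xi_j+\xi_j^{-1}$ with $\xi_j$ of positive order. Then
$$\mathcal{F}=u(t)\prod_j(1-x\xi_j)(1-x^{-1}\xi_j),\qquad u(0)=1.$$
Taking logarithms and comparing powers of $x$ gives $u=1$ and $w_r=\sum_j\xi_j^r$. By Lemma \ref{lemma monomials}, $\xi_j=c_jt^{n_j}$. Thus $\mathcal{F}$ is a polynomial in $t$ of degree $2\sum n_j$, and $\sum n_j\leq m$.

By \eqref{equation wr}, the $c_j$ with $n_j=1$ are exactly the $m$ elements $q^{1/2}\lambda_i$. There is no room for any other $\xi_j$. Therefore $v_r=\sum_i(\lambda_it)^r$, and
$$R_0\prod_i(1-\lambda_it)(1-q\lambda_it)=R.$$
This identity of polynomials of bounded degree holds for almost all members of the sequence, a contradiction.
\end{proof}

\section{Geometric preliminaries}

Unless stated otherwise, the ground field in this section is algebraically closed of characteristic zero.

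\subsection{The Fourier coefficient}\label{subsection spinor}

Let $\gamma=\omega_1+\omega_8$, let $\g=\bigoplus\g_i$ be its grading, and let $Q=LU$ be the parabolic subgroup with $\uu=\g_{>0}$. We have $(\omega,\omega)=20$ and $(\omega,\gamma)=13$. The derived group of $L$ is $\Spin_{12}$, and $\g_{-1}=\mathbb{V}\oplus\mathbb{S}$ is the sum of the vector representation and a half-spin representation.

Let $V$ have basis $v_1,\dots,v_5$, and write $\mathbb{V}=V\oplus V^*\oplus\langle c,c'\rangle$, with quadratic form
$$v+v^*+yc+y'c'\longmapsto v^*(v)+y^2-y'^2.$$
The products $c'e$, for $e\perp c'$, make $\mathbb{S}$ a module over the Clifford algebra of $c'^\perp$. We identify it with $\wedge V$, where $V$ acts by multiplication, $V^*$ by contraction, and $c$ by $(-1)^{\deg}$. Put
$$\sigma=1+v_1v_2v_3v_4v_5,\qquad f=(c',\sigma)\in\g_{-1}.$$
By \cite{Ig}, the stabilizer of $\sigma$ in $\Spin_{11}$ is $H=\SL(V)$, and the quartic invariant is nonzero at $\sigma$. Hence the $L$-orbit of $f$ has dimension $68-24=44$ and is open. Since $2\gamma$ is the weighted Dynkin diagram of the orbit $A_4$ \cite{CM}, the element $f$ belongs to that orbit. Through the invariant form we also regard $f$ as a homomorphism $HU\to\Ga$, trivial on $H$.

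\subsection{The main orbit}

The lowest $\gamma$-eigenspace in the representation of highest weight $\omega$ has weight $-13$ and is isomorphic to $\wedge^3\mathbb{V}$. It cuts out on $X$ the variety $\OG$ of isotropic $3$-planes in $\mathbb{V}$, of dimension $21$. The open $Q$-orbit on $X$ is $X^0=U\cdot\OG$. Projection to the lowest eigenspace shows that each $U$-orbit in $X^0$ meets $\OG$ exactly once.

At the lowest weight line $x$, the algebra $\uu_x$ is spanned by the root spaces of
\begin{equation}\label{equation seven roots}
\alpha_8,\ \ \alpha_7+\alpha_8,\ \ \alpha_6+\alpha_7+\alpha_8,\ \ \alpha_1,\ \ \alpha_1+\alpha_3,\ \ \alpha_1+\alpha_3+\alpha_4,\ \ \alpha_1+\alpha_2+\alpha_3+\alpha_4.
\end{equation}
For any plane $x=\langle e_1,e_2,e_3\rangle$ it follows that $\uu_x\subset\g_1\simeq\mathbb{V}\oplus\mathbb{S}$ is the sum of $x$ and the four-dimensional image of Clifford multiplication by $e_1e_2e_3$. Thus $f$ vanishes on $\uu_x$ exactly when $x$ lies in
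$$Y=\{\langle e_1,e_2,e_3\rangle\in\OG\ :\ e_i\perp c',\ e_1e_2e_3\sigma=0\}.$$
From now on we fix
$$e_1=v_1+v_5^*,\qquad e_2=v_2+v_4^*,\qquad e_3=v_3-v_3^*+c,\qquad\xi_0=e_1\wedge e_2\wedge e_3,$$
and let $x_0\in\OG$ be the corresponding point. Let $N_1\subset N$ be the unipotent radical of type $(2,1,2)$. For $A\in\GL_2$ put $m(A)=\mathrm{diag}(A,1,J\,{}^t\!A^{-1}J)$, where $J=\left[\begin{smallmatrix}&1\\1&\end{smallmatrix}\right]$.

\begin{lem}\label{lemma main orbit}
\leavevmode
\begin{enumerate}
\item The point $x_0$ lies in $Y$, and $e_1e_2\sigma$, $e_1e_3\sigma$, $e_2e_3\sigma$ are linearly independent.
\item The stabilizer of $x_0$ in $H$ is
$$H_0=m(\GL_2)\ltimes\{n\in N_1:n_{13}=n_{35},\ n_{23}=n_{34}\},$$
and $m(A)\xi_0=\det(A)\xi_0$.
\item The variety $Y$ is irreducible of dimension $14$, and $Hx_0$ is open in it.
\end{enumerate}
\end{lem}

\begin{proof}
(1) We have $e_3\sigma=(1+v_3)-(v_1v_2v_4v_5+v_1v_2v_3v_4v_5)$. The operator $e_1e_2$ sends each bracket to $v_1v_2+v_1v_2v_3$, so $x_0\in Y$. Also $e_1e_2\sigma=v_1v_2+v_1v_2v_3$, while the other two spinors have components $v_1$ and $v_2$ in degree one.

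(2) The stabilizer preserves $x_0\cap(V\oplus V^*)=\langle e_1,e_2\rangle$. The stabilizer of this plane in $H$ is $m(\GL_2)N_1$. The group $m(\GL_2)$ fixes $e_3$, and for $n\in N_1$ we have
$$ne_3=e_3+n_{13}v_1+n_{23}v_2+n_{34}v_4^*+n_{35}v_5^*.$$

(3) The variety $Y$ is the zero locus of the section $f$ of a rank $7$ bundle generated by $\g_{-1}$. Since $f$ is in the open $L$-orbit, $Y$ is smooth of pure dimension $14=\dim H/H_0$. Each component contains a $B$-fixed point. Of the four $B$-stable isotropic $3$-planes in $c'^\perp$, the two contained in $V$ or $V^*$ are not in $Y$. The others are $\langle v_1,v_2,v_5^*\rangle$ and $\langle v_1,v_4^*,v_5^*\rangle$. They are the limits, as $y\to\infty$, of the points
$$\langle e_1,e_2+yv_1,e_3+yv_2\rangle\quad\text{and}\quad\langle e_1,e_2+yv_5^*,e_3+yv_4^*\rangle$$
of $Hx_0$. So $Y$ is connected.
\end{proof}

We call $\cO=HUx_0$ the \textit{main orbit}. The stabilizer of $x_0$ has trivial first Galois cohomology, so $\cO(k)=HU(k)x_0$. The set
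$$X'=(X\setminus X^0)\cup(UY\setminus\cO)$$
is closed, $HU$-stable and disjoint from $\cO$. It contains every $x\notin\cO$ for which $f$ vanishes on $\uu_x$.

\subsection{The remaining orbits}

The goal of this subsection is the following.

\begin{prop}\label{proposition degenerate}
There is a finite set $\mathcal{B}$ of cocharacters of $T$ with the following property. Let $k$ be a field of characteristic zero or at least $p_0$, and let $x\in X(k)\setminus\cO(k)$. If $f$ vanishes on $(\nn+\uu)_x$, then some $NU(k)$-translate of $x$ is an eigenline of nonzero weight for some $\beta\in\mathcal{B}$.
\end{prop}

Let $\mathfrak{r}_x=T_x^*X$ be the nilradical of $\g_x$, and put
$$\cM=\{(x,\eta)\in T^*X:\eta\in f+\mathfrak{q}\},\qquad X_f=\{x\in X:f\in\mathfrak{r}_x\}.$$
Thus $\cM$ is a fibre of the moment map for $U$. The group $U$ acts freely on $f+\mathfrak{q}$ \cite[Lemma 2.1]{GG}. Hence this moment map is submersive along $\cM$, which is smooth of pure dimension $208-90=118$. The action
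\begin{equation}\label{equation contraction}
y\cdot(x,\eta)=(\gamma(y)x,\ y\,\Ad(\gamma(y))\eta),\qquad y\in\Gm,
\end{equation}
commutes with $H$, and every point of $\cM$ has a limit in $X_f\times\{f\}$ as $y\to0$.

We use the standard decomposition of $\g$ under $A_4\times A_4$:
$$\g=\mathfrak{sl}(V)\oplus\mathfrak{sl}(V')\oplus(V\otimes\wedge^2V')\oplus(\wedge^2V\otimes V'^*)\oplus(V\otimes\wedge^2V')^*\oplus(\wedge^2V\otimes V'^*)^*.$$
Here $f$ is a regular nilpotent element of $\mathfrak{sl}(V')$. Choose a basis $v_i'$ with $fv'_{i+1}=v'_i$, in which $\gamma$ has weights $(-2,-1,0,1,2)$. The centralizer of $T\gamma(\Gm)$ in $G$ is a maximal torus. The fixed points of $T\gamma(\Gm)$ on $X$ are therefore the weight lines $x_\mu$, with $\mu$ in the Weyl orbit of $\omega$. The roots of $\g_{x_\mu}$ are those with $(\alpha,\mu)\geq0$.

Write $\mu=(a,b)$, where $a,b\in\Q^5$ have coordinate sum zero, and let $\epsilon_i$ be the weights of $T$ on $V$. Let $\Delta_\mu$ be the following signed multiset of weights of $T$, each taken up to sign. Start with the weights of $V\oplus V\oplus\wedge^2V$, and subtract the restriction to $T$ of one root from each pair $\pm\alpha$ orthogonal to $\mu$.

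\begin{lem}\label{lemma fixed points}
Suppose $x_\mu\in X_f$. Up to permuting $a$, and up to the symmetry which negates $a$ and $b$ and reverses $b$, the weight $\mu$ occurs in the following table.
$$\begin{array}{c|c|c|c}
5a&5b&\text{positive part of }\Delta_\mu&\text{negative part}\\\hline
(10,5,0,-5,-10)&(10,5,0,-5,-10)&\epsilon_1,\ \epsilon_5,\ \epsilon_1+\epsilon_2,\ \epsilon_4+\epsilon_5&\text{none}\\
(7,2,2,-3,-8)&(14,4,-1,-6,-11)&\epsilon_2,\ \epsilon_3,\ \epsilon_5,\ \epsilon_1+\epsilon_2,\ \epsilon_1+\epsilon_3&\epsilon_2-\epsilon_3\\
(4,4,-1,-1,-6)&(13,8,-2,-7,-12)&\epsilon_i,\ \epsilon_i+\epsilon_3,\ \epsilon_i+\epsilon_4\ \ (i=1,2)&\epsilon_1-\epsilon_2,\ \epsilon_3-\epsilon_4
\end{array}$$
\end{lem}

\begin{proof}
The condition $x_\mu\in X_f$ says that $b=(2,1,0,-1,-2)+\delta$ for a dominant weight $\delta$ of $\mathfrak{sl}(V')$. We have $|a|^2+|b|^2=20$. So $\delta$ is zero, a fundamental weight, or the highest root. In the last case $a=0$ and $\mu$ is orthogonal to $60$ roots, whereas $\omega$ is orthogonal to $32$.

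Up to the symmetry, this leaves the three listed values of $b$, with $|a|^2=10$, $26/5$ and $14/5$. These norms and the conditions $a_i+b_j+b_l\in\Z$ determine $a$ up to permutation. The last two columns follow by listing the solutions of $a_i+b_j+b_l=0$, of $a_i+a_j=b_l$, and of $a_i=a_j$. There are sixteen in each row.
\end{proof}

\begin{lem}\label{lemma irreducible}
The variety $\cM$ is irreducible.
\end{lem}

\begin{proof}
The part of $\cM$ over $X^0$ is an affine space bundle over $UY$, so it is irreducible by Lemma \ref{lemma main orbit}. Since $\cM$ is smooth and contracts to $X_f$, it suffices to show that each connected component of $X_f$ meets $X^0$.

Each component contains a point $x_\mu$ fixed by the connected solvable group generated by $B$, $\gamma(\Gm)$ and the unipotent radical of the centralizer of $f$. The Lie algebra of this radical contains
$$V\otimes(v_1'\wedge v_4'-v_2'\wedge v_3')\quad\text{and}\quad V^*\otimes(v_2'^*\wedge v_5'^*-v_3'^*\wedge v_4'^*).$$
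Since $\g_{x_\mu}$ is a sum of weight spaces, we get $a_i+b_2+b_3\geq0$ and $-a_j-b_3-b_4\geq0$ for all $i,j$. Hence $a_j-a_i\leq b_2-b_4$. This excludes the first two rows of the table. In the third row $(\mu,\gamma)=-13$, so $x_\mu\in\OG$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{proposition degenerate}]
Suppose first that $k$ has characteristic zero. After translating $x$ by $NU(k)$, we may assume that a maximal torus $S$ of $(BU)_x$ lies in $T$. We must show that $S$ acts nontrivially on the line $x$, and for this we may extend scalars. Let $H_S$ and $U_S$ be the centralizers of $S$, and put $r=4-\dim S$.

\textit{Step 1: a lower bound for dimensions.} For $\lambda\in(\mathfrak{t}/\mathfrak{s})^*$, the linear form $\lambda+f$ on $\mathfrak{b}+\uu$ vanishes on $(\mathfrak{b}+\uu)_x$. It is therefore induced by an $S$-invariant covector at $x$. As $\lambda$ varies, all such covectors form an affine subspace of the fixed locus $\cM^S$. Let $Z\subset\cM^S$ be an irreducible $H_SU_S$-stable closed subvariety containing this subspace. We claim that
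\begin{equation}\label{equation lower bound}
\dim Z\geq\dim(H_S/S)+\dim U_S+r.
\end{equation}
Indeed, the equivariant moment map $Z\to(\mathfrak{h}_S/\mathfrak{s})^*$ attains every value of the invariant polynomials, so it is dominant. Its differential is surjective at a general point of $Z$. At that point the moment map of $(H_S/S)U_S$ on $T^*(X^S)$ is submersive, so the stabilizer is finite. The orbits lie in the fibres of a dominant map to the invariant quotient, which has dimension $r$. This proves the claim.

\textit{Step 2: $S$ is nontrivial.} Otherwise, take for $Z$ a component of the preimage of $X'$ in $\cM$. Then \eqref{equation lower bound} gives $\dim Z\geq24+90+4=118$. But $Z$ is a proper closed subset of $\cM$, contradicting Lemma \ref{lemma irreducible}.

\textit{Step 3: reduction to the table.} Suppose that $S$ acts trivially on the line $x$. Take for $Z$ the connected component of the smooth variety $\cM^S$ containing the subspace of Step 1. By \eqref{equation contraction} and the fixed point theorem, it contains a point $(x_\mu,f)$. The weight of $S$ on lines is locally constant on $X^S$, so $a$ vanishes on $\mathfrak{s}$.

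Let $\nu$ be the signed number of weights in $\Delta_\mu$ which vanish on $\mathfrak{s}$. As a representation of $T$, the space $\g_0$ is the sum of $\mathfrak{h}$, four trivial summands, $V\oplus V\oplus\wedge^2V$, and the dual of the latter. Therefore
$$\dim Z-\dim U_S=2\dim_{x_\mu}X^S-2\dim U_S=\dim H_S-4+2\nu.$$
Comparison with \eqref{equation lower bound} gives $\nu\geq r$. On the other hand, $r$ is at least the rank of the span of $a$ and the vanishing weights.

\textit{Step 4: the inequality $\nu\geq r$ is impossible.} Using $\sum\epsilon_i=0$, the weight $a$ in the three rows is
$$\epsilon_1-\epsilon_5+(\epsilon_1+\epsilon_2)-(\epsilon_4+\epsilon_5),\qquad2\epsilon_1+\epsilon_2+\epsilon_3-\epsilon_5,\qquad2\epsilon_1+2\epsilon_2+\epsilon_3+\epsilon_4.$$
Suppose first that no weight of the negative part vanishes on $\mathfrak{s}$.
\begin{itemize}
\item In row one, the vanishing weights form a proper subset of a basis in which all coordinates of $a$ are nonzero.
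\item In row two, they lie in a set $\{\epsilon_5,\epsilon_i,\epsilon_1+\epsilon_j\}$ with $i,j\in\{2,3\}$.
\item In row three, they lie in a set $\{\epsilon_i,\epsilon_1+\epsilon_j,\epsilon_2+\epsilon_l\}$ with $i\leq2$ and $\{j,l\}=\{3,4\}$.
\end{itemize}
In each case these weights together with $a$ are linearly independent, so $r>\nu$.

Now suppose that $e\geq1$ weights of the negative part vanish. They contribute $-e$ to $\nu$ and $e$ to the rank. Group the positive weights into classes modulo their span. The distinct vanishing classes are linearly independent, and a class of size $n$ contributes $n$ to $\nu$ and $1$ to the rank. So $\nu\geq r$ requires $\sum(n-1)\geq2e$, the sum running over vanishing classes. With all equalities understood on $\mathfrak{s}$, the cases are as follows.
\begin{itemize}
\item In row two, both classes of size two must vanish, so $\epsilon_1=\epsilon_2=\epsilon_3=0$.
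\item In row three with $\epsilon_1=\epsilon_2$ and $\epsilon_3\neq\epsilon_4$, we get $\epsilon_1=\epsilon_2=\epsilon_j=0$ for $j=3$ or $4$.
\item In row three with $\epsilon_1\neq\epsilon_2$ and $\epsilon_3=\epsilon_4$, at most one class of size two vanishes, which is not enough.
\item In row three with $e=2$, the classes have sizes two and four. Both must vanish, so $\epsilon_1=\dots=\epsilon_4=0$.
\end{itemize}
In every surviving case, $a|_{\mathfrak{s}}=0$ forces $\mathfrak{s}=0$. This contradicts Step 2.

Only finitely many subtori $S$ and weights on $S$-fixed lines occur, so a finite set $\mathcal{B}$ suffices. With $\mathcal{B}$ fixed, the proposition is a first-order statement about $k$. It holds in all fields of characteristic zero, and hence in all fields of sufficiently large characteristic.
\end{proof}

In these characteristics the exponential identifies $(\nn+\uu)_x$ with $(NU)_x$. So if $f$ is nonzero on the former, then $\psi\circ f$ is nontrivial on the local and adelic points of the latter.

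\section{Automorphic preliminaries}

\subsection{The local integral}

Put $U_0=U_{x_0}$ and $N_0=N\cap H_0$. The generic character
$$\psi_N(n)=\psi(n_{12}+n_{23}-n_{34}+n_{45})$$
is trivial on $N_0$. Over a local field, for a section $\Phi_s$ and a $\psi_N$-Whittaker function $W$, define
\begin{equation}\label{equation local integral}
F(h)=\int_{U_0\backslash U}\Phi_s(h^{-1}u^{-1}\xi_0)\,\psi(f(u))\,du,\qquad I(W,\Phi_s)=\int_{N_0\backslash H}W(h)F(h)\,dh.
\end{equation}
We use the same notation adelically.

Let $p\in\Spin_{12}$ multiply $\xi_0$ by $\chi(p)$. The roots \eqref{equation seven roots} have total inner product $-3$ with $\alpha_5$, so $p$ has determinant $\chi(p)^{-3}$ on $\uu/\uu_0$. In particular,
\begin{equation}\label{equation equivariance}
F(m(A)h)=|\det A|^{s+2}F(h),
\end{equation}
and $F$ is left invariant under $N_1\cap H_0$. Write $h=p\kappa$ by the Iwasawa decomposition of $\Spin_{12}$. Since $h$ fixes $f$, conjugating $u$ by $p$ gives
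\begin{equation}\label{equation Iwasawa}
F(h)=\|h^{-1}\xi_0\|^{-s-2}\int_{U_0\backslash U}\Phi_s(\kappa^{-1}u^{-1}\xi_0)\,\psi(f(\kappa^{-1}u\kappa))\,du.
\end{equation}
At the bad places we use here a norm invariant under a maximal compact subgroup, with $\|\xi_0\|=1$. For $\mathrm{Re}(s)\gg0$ the last integral is dominated by a standard intertwining integral, so it is bounded in $\kappa$.

Representatives for $N_0\backslash N$ are the elements $n(y)$, $y=(y_0,y_1,y_2)$, whose inverses act by
$$v_2\mapsto v_2+y_0v_1,\qquad v_3\mapsto v_3+y_1v_1+y_2v_2$$
and fix the other $v_i$. We have $\psi_N(n(y))=\psi(-y_0-y_2)$ and
$$n(y)^{-1}\xi_0=e_1\wedge(e_2+y_0v_1)\wedge(e_3+y_1v_1+y_2v_2).$$
Expanding this product shows that, at a good place,
\begin{gather}
\|n(y)^{-1}\xi_0\|=\max(1,|y_0|,|y_1|,|y_2|,|y_0y_2|),\label{equation norm}\\
\|\tau^{-1}n(y)^{-1}\xi_0\|\geq\max(|\tau_1|^{-1},|\tau_5|)\max(|\tau_2|^{-1},|\tau_4|)\qquad(\tau\in T).\label{equation norm bound}
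\end{gather}
At the other places these relations hold up to constants. Together with \eqref{equation Iwasawa} and the gauge estimates for Whittaker functions \cite[\S2]{JPS}, they give absolute convergence of the local and adelic integrals $I$ for $\mathrm{Re}(s)\gg0$.

\subsection{Unfolding}\label{subsection unfolding}

Two Fourier expansions lead from $H_0$ to the Whittaker model. Both can be read off from Lemma \ref{lemma main orbit}.
\begin{itemize}
\item[(F1)] The group $N_1\cap H_0$ is normal in $N_1$, with quotient $\Ga^2$. The group $\GL_2(k)$ acts transitively on the nontrivial characters of $[\Ga^2]$. The stabilizer of $\psi_1(n)=\psi(n_{23}-n_{34})$ is the group $P_2(k)$ of matrices with last row $(0,1)$.
\item[(F2)] We have $m(P_2)N_1=\theta(\Gm)N'$, where $N'=\{n\in N:n_{12}+n_{45}=0\}$. The extensions of $\psi_1$ from $[N']$ to $[N]$ are $\psi_1(n)\psi(y(n_{12}+n_{45}))$ for $y\in k$. Those with $y\neq0$ are permuted simply transitively by $\theta(k^\times)$.
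\end{itemize}

\begin{prop}\label{proposition unfolding}
Let $k$ be a number field, and let $\varphi\in\pi$ and $\Phi_s$ be factorizable. Write $\prod W_v$ for the $\psi_N$-Whittaker function of $\varphi$. For $\mathrm{Re}(s)\gg0$ and compatible measures, $\mathcal{I}(\varphi,\Phi_s)=\prod_vI_v(W_v,\Phi_{s,v})$.
\end{prop}

\begin{proof}
Points outside $\cO\cup X'$ contribute zero to the integral over $[U]$.

Fix a finite place $v$ at which $\pi$ is unramified, and fix the data at all other places. The contribution of $X'(k)$ is an equivariant pairing between $\pi_v$ and the restrictions of sections to $X'(k_v)$. Suppose it is nonzero. Embed $\pi_v^\vee$ in an unramified principal series and evaluate at the identity. This gives a nonzero distribution on $X'(k_v)$, equivariant for $(NU,\psi\circ f)$ and for a character $\eta$ of $T(k_v)$ independent of $s$.

By \cite[Theorems 6.9 and 6.15]{BZ}, some $BU(k_v)$-orbit carries a nonzero distribution with the same equivariance. Proposition \ref{proposition degenerate} then gives $\eta(\beta(\varpi))=q^{as+b}$, where $(\beta,a,b)$ ranges over a finite set and $a\neq0$. This is impossible for large $\mathrm{Re}(s)$.

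The main orbit contributes $\int_{H_0(k)\backslash H(\A)}\varphi(h)F(h)\,dh$. Expand $\varphi$ by (F1) and then by (F2). The two degenerate terms factor through the constant terms of types $(2,1,2)$ and $(1,3,1)$, and vanish. What remains is the adelic integral $I$ of \eqref{equation local integral}, which factors.
\end{proof}

\subsection{The first coefficient}\label{subsection first}

Now let $k$ be a nonarchimedean local field of residue characteristic at least $p_0$. Let $\psi$ have conductor $\oo$, let $\Phi_s(\xi)=\|\xi\|^{-s-5}$, and let $W$ be the normalized spherical Whittaker function with Satake parameter $z\in\mathrm{PGL}_5(\C)$. The formula of \cite{CS} turns $I(W,\Phi_s)$ into
\begin{equation}\label{equation series}
I_k(z,t)=\sum_{\lambda}q^{(\rho,\lambda)}\chi_\lambda(z)\int_{k^3}F(n(y)\varpi^\lambda)\,\psi(-y_0-y_2)\,dy.
\end{equation}
Here $\lambda$ runs over dominant cocharacters of $T$, and $\chi_\lambda$ is the irreducible character of highest weight $\lambda$. By \eqref{equation Iwasawa} and \eqref{equation norm bound}, this is a power series in $t$ whose coefficients are finite sums of characters. Conjugating by $\gamma(y)\rho(y)$, $y\in\oo^\times$, shows that it does not depend on $\psi$.

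\begin{lem}\label{lemma F1}
We have $F(h)=\|h^{-1}\xi_0\|^{-s-2}(1+O(t))$ and
$$F(1)=1-(q^{-2}+2q^{-3}+q^{-4}+q^{-5})\,t+O(t^2).$$
\end{lem}

\begin{proof}
Conjugating by $\Spin_{12}(\oo)$, we take $\xi_0$ to be a lowest weight vector. Write $P=MN_P$. Then $U_0\backslash U\simeq U\cap N_P$. For $n\in N_P$ we have $\|n\xi_0\|\geq1$, with equality exactly on $N_P(\oo)$. With \eqref{equation Iwasawa}, this proves the first assertion.

The abelianization of $N_P$ is $\mathsf{A}\otimes\wedge^2\mathsf{B}$, with $\dim\mathsf{A}=4$ and $\dim\mathsf{B}=5$. Let $\mathcal{C}$ be the $M$-orbit of a root vector in it. This is the punctured cone over $\PP^3\times\mathrm{Gr}(2,5)$. We claim that
$$\{n\in N_P:\|n\xi_0\|=q\}=\bigsqcup_{w\in\mathcal{C}(\F_q)}N_P(\oo)\exp(\varpi^{-1}\tilde w),$$
where $\tilde w\in\mathcal{C}(\oo)$ is any lift of $w$. The cosets are distinct, and they lie in the left side by a computation in the $\SL_2$ of $\alpha_5$. By the Gindikin--Karpelevich formula, the left side has volume
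$$(q-1)\sum_{(\alpha,\omega)=1}q^{\mathrm{ht}(\alpha)-1}=\#\mathcal{C}(\F_q).$$
This proves the claim. Hence the coefficient of $t$ in $F(1)$ is $q^{-5}\sum\bar\psi(f(w))$, summed over $w\in\mathcal{C}(\F_q)\cap\uu$, for a nontrivial character $\bar\psi$ of $\F_q$.

The grading by $\gamma$ splits $\mathsf{A}=\mathsf{A}_0\oplus\mathsf{A}_1$ and $\mathsf{B}=\mathsf{B}_0\oplus\mathsf{B}_1$, with $\mathsf{A}_1$ and $\mathsf{B}_1$ of dimension one. The part of degree zero is $\mathsf{A}_0\otimes\wedge^2\mathsf{B}_0$. So $\mathcal{C}\cap\uu$ is the union of its intersections with $\mathsf{A}_1\otimes\wedge^2\mathsf{B}$ and with $\mathsf{A}\otimes\mathsf{B}_0\otimes\mathsf{B}_1$.

On the first space, $f$ is an alternating form of rank $4$ on $\mathsf{B}$, because $c'$ is anisotropic in $x_0^\perp/x_0$. Summing over pairs of independent vectors modulo $\SL_2(\F_q)$ gives
$$\frac{q^6-(q^6+q^5-q)}{q^3-q}=-q^2-1.$$
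On the second space, $f$ is a bilinear form whose rank is the dimension of the span of the $e_ie_j\sigma$. This is $3$ by Lemma \ref{lemma main orbit}, so the sum is
$$\frac{q^5-2q^4+1}{q-1}=q^4-q^3-q^2-q-1.$$
The intersection of the two sets has $q^4-1$ points, and $f$ vanishes on it. The total is $-(q^3+2q^2+q+1)$.
\end{proof}

Let $\cN_k$ be the local factor of \eqref{equation N}, and put $J_k(z,t)=\cN_k(s)I_k(z,t)$.

\begin{prop}\label{proposition first order}
We have $J_k(z,t)=1+\mathrm{tr}(\Ad z)\,t+O(t^2)$.
\end{prop}

\begin{proof}
By \eqref{equation norm bound}, only $\lambda=0$ and $\lambda=\theta$ contribute to \eqref{equation series} modulo $t^2$. We have
$$\varpi^{-\theta}n(y_0,y_1,y_2)^{-1}\xi_0=\varpi^{-1}n(y_0/\varpi,y_1/\varpi,y_2)^{-1}\xi_0.$$
This vector has norm $q$ exactly on $\varpi\oo\times\varpi\oo\times\oo$. So $\theta$ contributes
$$q^4\chi_\theta(z)\cdot q^{-2}\cdot q^{-s-2}=\mathrm{tr}(\Ad z)\,t.$$
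For $\lambda=0$, the integral points contribute $F(1)$. The integral of $\psi(-y_0-y_2)$ over the set where \eqref{equation norm} is at most $q$ equals $-q$. So the set where it equals $q$ contributes $-(q+1)q^{-s-2}$. Altogether,
$$I_k(z,t)=1+\big(\mathrm{tr}(\Ad z)-q^{-1}-2q^{-2}-2q^{-3}-q^{-4}-q^{-5}\big)t+O(t^2).$$
The first line of \eqref{equation N} cancels the negative terms.
\end{proof}

\subsection{The normalized Eisenstein series on a curve}

Let $k=\F_q(C)$, and let $E(g,s)$ be the Eisenstein series of the section $\|\xi\|^{-s-5}$. Put $\zeta^*(s)=q^{(g_C-1)s}\zeta_C(s)$, so that $\zeta^*(s)=\zeta^*(1-s)$. Let $\cN_C$ and $\cN^*$ be the product \eqref{equation N} formed with $\zeta_C$ and with $\zeta^*$. The coefficients of $s$ in \eqref{equation N} add up to $44$. Therefore
\begin{equation}\label{equation completed}
\cN^*(s)=\mathrm{const}\cdot t^{-44(g_C-1)}\cN_C(s).
\end{equation}

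\begin{lem}\label{lemma Eisenstein}
There is a nonzero Laurent polynomial $d(t)$, depending only on $q$ and with exponents bounded independently of $q$, such that $d(t)\cN^*(s)E(g,s)$ is a Laurent polynomial in $t$ for every $g$. Both are invariant under $t\mapsto1/(qt)$.
\end{lem}

\begin{proof}
Under a principal $\mathfrak{sl}_2$ of $M$, the root spaces with $(\alpha,\omega)=j$ form irreducible modules of dimensions
$$10,8,6,6,4,4,2;\qquad9,7,5,5,3,1;\qquad8,6,4,2;\qquad7,3;\qquad4$$
for $j=1,\dots,5$. A module of dimension $n$ accounts for the factor $\zeta(js+(n+1-j)/2)$ of \eqref{equation N}. This factor equals $\zeta(j(s+5)+1-i)$, where $i$ is the height of its lowest vector.

The constant term of $E$ along the Borel subgroup is a sum, over Weyl elements $w$ positive on the positive roots of $M$, of monomials in $t$ multiplied by
$$c_w(s)=\prod_{\alpha>0,\ w\alpha<0}\frac{\zeta^*\big((\alpha,\omega)(s+5)-\mathrm{ht}(\alpha)\big)}{\zeta^*\big((\alpha,\omega)(s+5)+1-\mathrm{ht}(\alpha)\big)}.$$
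For the longest $w$, the product telescopes to $\cN^*(1-s)/\cN^*(s)$. By the rationality and functional equation of Eisenstein series \cite{BL}, $\cN^*E$ is a rational function of $t$, invariant under $s\mapsto1-s$.

Let $n_w(j,i)$ count the roots in the product with $(\alpha,\omega)=j$ and height $i$. The factor $\zeta^*(j(s+5)+1-i)$ occurs in the denominator of $c_w$ with exponent $n_w(j,i)-n_w(j,i-1)$. The span of the root spaces in the product is stable under the lowering operator of the $\mathfrak{sl}_2$. So this exponent is at most the number of irreducible modules at level $j$ whose lowest vector has height $i$.

Thus $\cN^*c_w$ is a product of zeta functions with nonnegative exponents. Their poles depend only on $q$, and we choose a symmetric $d(t)$ which clears them all. If $d\,\cN^*E$ had a pole in $\C^\times$, its leading coefficient would be an automorphic form with no nonzero cuspidal component. Such a form is zero \cite[I.3.4]{MW}.
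\end{proof}

\section{The unramified computation}

We can now prove the local identity. Together with Proposition \ref{proposition unfolding}, it gives Theorem \ref{theorem A}.

\begin{thm}\label{theorem local}
For every nonarchimedean local field $k$ of residue characteristic at least $p_0$, and every Satake parameter $z$,
$$\cN_k(s)\,I_k(z,q^{-s})=\det\big(1-q^{-s}\Ad(z)\big)^{-1}$$
as power series in $q^{-s}$.
\end{thm}

We verify the hypothesis of Theorem \ref{theorem B} in \S\ref{subsection Poincare} and \S\ref{subsection degree}, and conclude in \S\ref{subsection conclusion}.

\subsection{Comparison with a Poincar\'e series}\label{subsection Poincare}

Let $k=\F_q(C)$ have characteristic at least $p_0$, with $g_C\leq1$. Choose a place $\infty$ of degree one. Write $\psi_v(y)=\psi_v^{\mathrm{ur}}(\partial_vy)$, with $\psi_v^{\mathrm{ur}}$ of conductor $\oo_v$. The idele $\partial$ satisfies $|\partial|^s=t^{2g_C-2}$. As in \cite{BZSV,CV}, we compensate for the conductor by a translation, and put
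$$\Theta(h)=\int_{[U]}E(uh\gamma(\partial)^{-1},s)\,\psi(f(u))\,du.$$
There are finitely many points of bounded height on $X$. So $\Theta(h)$ is a Laurent series in $t$, and its coefficients are unramified functions on $[H]$.

The main orbit contributes $\Theta_{\cO}(h)=\sum_{H_0(k)\backslash H(k)}F(\delta h)$, where $F$ is formed with the translated section. Conjugating $u$ by $\gamma(\partial)$ and using $\gamma(\partial)\xi_0=\partial^{-13}\xi_0$, we find
\begin{equation}\label{equation global F}
F(h)=\mathrm{const}\cdot|\partial|^{13s}\prod_vF_v(h_v),
\end{equation}
where the $F_v$ are the unramified functions of \S\ref{subsection first}. Here and below, ``const'' is nonzero and independent of $s$. With the self-dual measure on $\A^3$, define
$$\ell(h)=\int_{N_0(\A)\backslash N(\A)}F(nh)\psi_N(n)\,dn,\qquad\cP(h)=\sum_{N(k)\backslash H(k)}\ell(\delta h).$$
The function $\ell(\rho(\partial)^{-1}h)$ is an unramified Whittaker function, so it is supported on dominant cocharacters. By \eqref{equation norm bound}, each coefficient of $\cP$ has compact support on $[H]$.

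\begin{lem}\label{lemma Hecke}
There is a finite set of triples $(\beta,a,b)$, with $\beta$ a cocharacter, $a\in\Z\setminus\{0\}$ and $b\in\frac12\Z$, independent of $q$ and $C$, with the following property. The product
$$r(z,t)=\prod(z^\beta-q^bt^a)$$
is invariant under the Weyl group of $H$ and under $t\mapsto1/(qt)$. If $\mathbf{r}$ is the Hecke operator at $\infty$ with Satake transform $r$, then $\mathbf{r}\Theta$ and $\mathbf{r}\cP$ have the same constant term along $N$.
\end{lem}

\begin{proof}
We collect the necessary factors, and then enlarge the set of triples to obtain the two symmetries.

\textit{Step 1: the other orbits.} The constant term of $\Theta-\Theta_\cO$ is a sum over the $NU(k)$-orbits in $X(k)\setminus\cO(k)$. An orbit contributes zero unless $f$ is trivial on its stabilizers. In that case, choose a representative $x=[\xi]$ and $\beta\in\mathcal{B}$ as in Proposition \ref{proposition degenerate}. The contribution is a multiple of
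$$\tau\longmapsto\int_{(NU)_x(\A)\backslash NU(\A)}\|\gamma(\partial)\tau^{-1}u^{-1}\xi\|^{-s-5}\psi(f(u))\,du,\qquad\tau\in T(\A).$$
Translation by $\beta(\varpi_\infty)$ multiplies this function by $q^bt^a$. Here $a\neq0$ is the weight of $\beta$ on $\xi$, and $b$ lies in a fixed finite set. Hecke operators act on normalized constant terms by translations, through their Satake transforms. So finitely many factors of the stated form annihilate all these contributions.

\textit{Step 2: Poisson summation.} Apply Poisson summation to $\Theta_\cO$ along the group $\Ga^2$ of (F1), and then along the group $N/N'$ of (F2). This gives
\begin{equation}\label{equation Poisson}
\Theta_\cO(h)=\sum_{m(\GL_2(k))N_1(k)\backslash H(k)}F_1(\delta h)+\sum_{\theta(k^\times)N(k)\backslash H(k)}F_2(\delta h)+\cP(h),
\end{equation}
where
$$F_1(h)=\int_{(N_1\cap H_0)(\A)\backslash N_1(\A)}F(nh)\,dn,\qquad F_2(h)=\int_{N_0(\A)\backslash N(\A)}F(nh)\psi_1(n)\,dn.$$
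The function $F_1$ is left invariant under $N_1(\A)$. By \eqref{equation equivariance}, it is an eigenfunction of the cocharacter $m(y\cdot\mathrm{Id})$, with eigenvalue $|y|^{2s+b_1}$. The function $F_2$ is left invariant under the unipotent radical of type $(1,3,1)$, and is an eigenfunction of $\theta(y)$, with eigenvalue $|y|^{s+b_2}$. The numbers $b_1,b_2$ are absolute constants.

Each of these cocharacters is central in the corresponding Levi subgroup. Hecke operators act on $F_i$ through the Hecke algebra of that Levi subgroup. So two more factors of the stated form make $\mathbf{r}$ annihilate $F_1$ and $F_2$.

\textit{Step 3: finiteness.} We justify \eqref{equation Poisson} for a fixed $h$ and a fixed power of $t$. By \eqref{equation Iwasawa}, only arguments with $\|h^{-1}\delta^{-1}n^{-1}\xi_0\|$ bounded occur. By \eqref{equation norm}, Poisson summation is then applied to locally constant functions of compact support.

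The component of $\xi_0$ along $c$ is $e_1\wedge e_2$. It is fixed by $N_1$, and its line has stabilizer $m(\GL_2)N_1$. Finiteness of points of bounded height shows that the first summation involves finitely many cosets.

In turn, $e_1\wedge e_2$ has the component $v_1\wedge v_2+v_5^*\wedge v_4^*$. This vector is fixed by $N$. The stabilizer $H_2$ of its line is generated by $N_1$ and the matrices $\mathrm{diag}(A,1,A')$ in $H$. So the second summation involves finitely many cosets of $H_2(k)$. Within one such coset, the classes modulo $\theta(k^\times)N(k)$ give distinct conjugates of the character $\psi_1$ of $[N_1]$. A class contributes only if its character is trivial on a fixed compact open subgroup of $N_1(\A)$, and there are finitely many such characters.
\end{proof}

\subsection{The degree of the Euler product}\label{subsection degree}

For $z$ in a nonempty open subset of the dual torus, the spherical Borel Eisenstein series $\varphi_z$ on $H$ converges for every $C$. Its Satake parameter at $v$ is $z^{\deg v}$. Put
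$$Z_C(z,t)=\prod_vJ_{k_v}(z^{\deg v},t^{\deg v}).$$

\begin{prop}\label{proposition degree}
For such $z$ there is a nonzero polynomial $R$, independent of $C$ and of absolutely bounded degree, such that $RZ_C$ is a polynomial of degree $\deg R+24(2g_C-2)$.
\end{prop}

\begin{proof}
Let $W$ be the $\psi_N$-Whittaker coefficient of $\varphi_z$. By \cite{CS}, the function $W(\rho(\partial)^{-1}h)$ is a nonzero multiple of the product of the normalized spherical Whittaker functions. Unfolding $\cP$ coefficient by coefficient gives
$$\int_{[H]}\varphi_z\cP=\mathrm{const}\int_{N_0(\A)\backslash H(\A)}W(h)F(h)\,dh.$$
Replace $h$ by $\rho(\partial)^{-1}h$. Since $\rho(\partial)=m(\mathrm{diag}(\partial^2,\partial))$, equation \eqref{equation equivariance} produces the factor $|\partial|^{-3s}$. With \eqref{equation global F}, the total is $|\partial|^{10s}=t^{20(g_C-1)}$. By \eqref{equation completed},
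\begin{equation}\label{equation pairing}
\int_{[H]}\varphi_z\cdot d\,\cN^*\,\mathbf{r}\cP=\mathrm{const}\cdot d(t)\,r(z^{-1},t)\,t^{-24(g_C-1)}Z_C(z,t).
\end{equation}

Write $d\,\cN^*\mathbf{r}\Theta=\sum\Theta_nt^n$ and $d\,\cN^*\mathbf{r}\cP=\sum\cP_nt^n$. Lemma \ref{lemma Eisenstein} and the symmetry of $r$ give $\Theta_n=q^n\Theta_{-n}$. By Lemma \ref{lemma Hecke}, the compactly supported function $\cP_n-q^n\cP_{-n}$ has zero constant term along $N$. It is therefore orthogonal to $\varphi_z$.

The series \eqref{equation pairing} has finitely many negative powers of $t$. It follows that it is a Laurent polynomial, invariant under $t\mapsto1/(qt)$.

Let $-e$ be the lowest exponent in $d(t)r(z^{-1},t)$, and put $R=t^ed(t)r(z^{-1},t)$. By symmetry, $\deg R=2e$. Since $Z_C(z,0)=1$, the lowest exponent in \eqref{equation pairing} is $-e-24(g_C-1)$, and the highest is its negative. Hence $RZ_C$ is a polynomial of degree $2e+48(g_C-1)$.
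\end{proof}

\subsection{Proof of Theorem \ref{theorem local}}\label{subsection conclusion}

\subsubsection{Positive characteristic}
By Propositions \ref{proposition first order} and \ref{proposition degree}, Theorem \ref{theorem B} applies with $m=24$, with $\lambda_i$ the eigenvalues of $\Ad(z)$, and with $J_d(t)=J_{\F_{q^d}((\varpi))}(z^d,t)$. Take $p_0\geq q_0$. Then, for every power $q$ of a prime $p\geq p_0$,
$$Z_{\PP^1}(z,t)=\prod_{v\in|\PP^1|}\det\big(1-t^{\deg v}\Ad(z^{\deg v})\big)^{-1}.$$
The coefficients are polynomial in $z$, so this extends from our open set to all $z$.

Suppose the theorem fails in characteristic $p$. Let $n$ be least such that the coefficients of $t^n$ differ for some field $\F_q((\varpi))$ and some $z$. In the product over $\PP^1$, places of degree at least two then contribute no error modulo $t^{n+1}$. The $q+1$ places of degree one all contribute the same nonzero error. This is a contradiction.

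\subsubsection{Characteristic zero}
We use the transfer principle \cite[Theorem 9.2.4]{CL} in the following form. For a motivic constructible function on $\Z^n$ and all sufficiently large residue characteristics, the vanishing of its specialization to a local field depends only on the residue field. Volumes of definable families of compact sets are such functions. So are sums of powers of $q$ with Presburger exponents over Presburger families of finite sets.

For dominant $\lambda$ and $n\geq0$, let $\Omega_{\lambda,n}$ be the compact set of pairs $(u,y)\in(U_0\backslash U)(k)\times k^3$ with
$$\|\varpi^{-\lambda}n(y)^{-1}u^{-1}\xi_0\|=q^n,$$
and put $\phi=f(u)-y_0-y_2$. Conjugation by $\gamma\rho(\oo^\times)$ preserves $\Omega_{\lambda,n}$ and multiplies $\phi$ by an arbitrary unit. Averaging over the units, we find that the coefficient of $\chi_\lambda t^n$ in $I_k$ is
$$q^{(\rho,\lambda)-5n}\Big(\mathrm{vol}\big(\Omega_{\lambda,n}\cap\{|\phi|\leq1\}\big)-\frac1{q-1}\mathrm{vol}\big(\Omega_{\lambda,n}\cap\{|\phi|=q\}\big)\Big).$$
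This is a motivic constructible function of $(\lambda,n)$.

So is the coefficient of $\chi_\lambda t^n$ in $\cN_k^{-1}\det(1-t\,\Ad z)^{-1}$. Indeed, $\cN_k^{-1}$ is a fixed polynomial in $t$ and $q^{-1}$. By Weyl's formula, the multiplicity of $\chi_\lambda$ in $\mathrm{Sym}^n\Ad$ is the alternating sum, over $w\in S_5$, of the number of monomials of degree $n$ and weight $w(\lambda+\rho)-\rho$.

The difference of the two functions vanishes over $\F_q((\varpi))$. After a last increase of $p_0$, it therefore vanishes over every local field with residue field $\F_q$. \qed

\subsection{Remarks on the result}

Two independent computations meet in the proof. Proposition \ref{proposition first order} finds $24$ weights in the first coefficient, and Proposition \ref{proposition degree} finds the degree $24=44-2(13-3)$. Theorem \ref{theorem B} applies because these numbers agree. Only the first computation is local.

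The factors $\zeta(2s)\zeta(3s)\zeta(4s)\zeta(5s)$ of $\cN(s)$ match the degrees of the invariants of $\mathfrak{sl}_5$, following the pattern observed by Ginzburg and Rallis \cite{GR}. Up to the other sixteen factors, the local integral is thus the graded trace of $z$ on the coordinate ring of the nilpotent cone. It is a nonabelian $L$-factor in the sense of \cite{CV}.

Our argument gives no explicit value for $p_0$, and says nothing about the unramified integral at smaller primes. We have also not treated the second integral of \cite{GH}, which is attached to $\mathrm{GSpin}_{11}$.

\end{document}
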